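\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Volumes of lattice polytopes of given degree]{Optimal upper bounds for volumes of lattice polytopes of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

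\begin{abstract}
Let $s\geq8$ and $k\geq1$ be integers. We determine the largest normalized volume of a lattice polytope, of any dimension, whose $h^*$-polynomial has degree $s$ and leading coefficient $k$. This is the optimal constant in Batyrev's boundedness conjecture. The maximum is attained exactly by the iterated pyramids over the Zaks--Perles--Wills simplex. The proof derives product-sum inequalities for the volumes of lattice projections by cutting down log canonical centers on an algebraic torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Upper bounds for volumes of lattice polytopes of given degree}
The Ehrhart series of a $d$-dimensional lattice polytope $P\subset\R^d$ has the form
$$\sum_{m\geq0}|mP\cap\Z^d|\,z^m=\frac{1+h_1^*z+\cdots+h_s^*z^s}{(1-z)^{d+1}},\qquad h_s^*\neq0.$$
The integer $s\leq d$ is the \emph{degree} of $P$. The coefficients of the numerator add up to the normalized volume $\Vol(P)=d!\vol(P)$. Batyrev \cite{Bat} conjectured that $\Vol(P)$ is bounded in terms of $s$ and $k=h^*_s$, independently of $d$. Haase, Nill and Payne \cite{HNP} proved this. Their bound is doubly exponential in $N=(s^2+19s-4)/2$ and grows at least like $k^N$.

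For $s=1$ the volume is $k+1$. For $s=2$, Treutlein \cite{Tre} extended Scott's inequality for polygons to all dimensions: $\Vol(P)\leq4(k+1)$, unless $k=1$ and $\Vol(P)=9$. This paper finds the optimal bound for every $s\geq8$.

Put $u_1=1$ and $u_{j+1}=u_j(u_j+1)$, so that $1+u_j$ runs through the Sylvester numbers $2,3,7,43,\dots$. Zaks, Perles and Wills \cite{ZPW} introduced the simplex
$$S_{s,k}=\conv\bigl(0,\,(1+u_1)e_1,\dots,(1+u_{s-1})e_{s-1},\,(k+1)u_se_s\bigr)\subset\R^s,$$
where $e_1,\dots,e_s$ is the standard basis. The \emph{lattice pyramid} over $P$ is $\conv(P\times\{0\},e_{d+1})$. It has the same $h^*$-polynomial as $P$.

\begin{thm}\label{main}
Let $s\geq8$, and let $P$ be a lattice polytope of dimension $d$ and degree $s$ with $h_s^*=k$. Then
$$\Vol(P)\leq(k+1)u_s^2.$$
Equality holds exactly when $P$ is unimodularly equivalent to the $(d-s)$-fold lattice pyramid over $S_{s,k}$.
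\end{thm}

The hypothesis $s\geq8$ is needed for the numerical estimates \eqref{numbers}. The degrees $3\leq s\leq7$ are not settled here.

\subsection{Upper bounds in terms of interior lattice points and adjoint sections}
One has $s=d$ exactly when $P$ has interior lattice points, and then $k$ is their number. In this case volume bounds go back to Hensley \cite{Hen}, Lagarias and Ziegler \cite{LZ}, and Pikhurko \cite{Pik}. The Zaks--Perles--Wills conjecture says that $S_{d,k}$ has the largest volume for $d\geq3$ (see \cite[Conjecture~1.5]{BK}). Averkov, Kr\"umpelmann and Nill proved it for simplices with $k=1$ \cite{AKN15}. For all $k$ they obtained the bound $(d+1)ku_d^2$ for simplices, and the bound $d!\,(d(2d+1)u_{2d+1})^dk$ for polytopes \cite{AKN20}. Reflexive polytopes are treated in \cite{BKN}, and dimension three in \cite{LTTZ}. Theorem~\ref{main} has the following special cases.

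\begin{cor}\label{cor}
Let $s\geq8$.
\begin{enumerate}
\item The Zaks--Perles--Wills conjecture holds in dimension $s$.
\item A Gorenstein polytope of degree $s$ has normalized volume at most $2u_s^2$, and this bound is attained in every dimension $d\geq s$.
\item Let $A$ be an ample Cartier divisor on a $d$-dimensional projective toric variety $X$. Suppose that $c=d+1-s$ is the least positive integer with $H^0(X,K_X+cA)\neq0$. Then $A^d\leq\bigl(h^0(X,K_X+cA)+1\bigr)u_s^2$.
\end{enumerate}
\end{cor}

\subsection{Upper bounds for covering radii}
The \emph{covering radius} $\mu(K)$ of a convex body $K\subset\R^d$ is the least $\lambda$ with $\lambda K+\Z^d=\R^d$. For a rational subspace $L$, let $K/L$ be the image of $K$ in $\R^d/L$. We call it a \emph{projection of rank} $d-\dim L$, and normalize its volume by the image of $\Z^d$. A vector $b\in\R_{>0}^d$ is \emph{admissible} for $K$ if
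$$b_1\cdots b_j\Vol(K/L)\geq1$$
for every $j\geq 1$ and every projection $K/L$ of rank $j$. The use of projections to estimate $\mu(K)$ goes back to Kannan and Lov\'asz \cite{KL}. Our basic tool is the following bound.

\begin{thm}\label{cover}
If $b$ is admissible for $K$, then $\mu(K)\leq b_1+\cdots+b_d$.
\end{thm}

The proof cuts down log canonical centers as in work on Fujita's conjecture \cite{AS,Hel,Kaw}. It uses the basis type divisors of \cite{FO} and, as in \cite{AZ}, bases adapted to two filtrations. To count lattice points with a loss that depends on $s$ but not on $d$, we need a refinement of it, Proposition~\ref{box}.

\subsection{Organization of this paper}
Section~2 contains lemmas on lattice polytopes, projections and log canonical centers. Theorem~\ref{cover} and its refinement are proved in Section~3. In Section~4 we attach a sequence of slopes to a lattice polytope of large volume. We show that these slopes obey the product-sum inequalities which Averkov \cite{Ave} found for barycentric coordinates, and that this determines them. Theorem~\ref{main} and Corollary~\ref{cor} are deduced in Section~5.

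\section{Preliminaries}

\subsection{Lattice polytopes}
We place a $d$-dimensional lattice polytope $P$ at height one in $\R^{d+1}$, so that $mP$ is the slice of $\cone(P)$ at height $m$. If $P$ has degree $s$, then by Ehrhart reciprocity $c=d+1-s$ is the least height of an interior lattice point of $\cone(P)$. There are $h_s^*$ such points at height $c$. Volumes in rational subspaces and quotients refer to the induced lattices, and a point has volume $1$.

Induction on $n$ gives
\begin{equation}\label{syl}
\prod_{j<n}(1+u_j)=u_n,\qquad\sum_{j<n}\frac1{1+u_j}=1-\frac1{u_n}.
\end{equation}
In particular the numbers $1+u_j$ are pairwise coprime.

\begin{lem}\label{centroid}
Let $Q$ be a lattice polytope of dimension $t\geq1$ with centroid $g$. Let $\ell$ be the primitive integral linear form which is nonnegative on $\cone(Q)$ and vanishes on a given facet $G$ of $Q$. Then $(t+1)\ell(g)\leq\Vol(Q)$. If equality holds, then $G$ is a simplex and $Q=\conv(G,q)$ for a vertex $q$ with $\ell(q)=\Vol(Q)$.

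Consequently, every interior lattice point $x$ of $\cone(Q)$ satisfies
$$x-\frac{t+1}{\Vol(Q)}\,g\in\cone(Q).$$
\end{lem}

\begin{proof}
By the Brunn--Minkowski inequality, $h\mapsto\vol(Q\cap\{\ell\geq h\})^{1/t}$ is concave on $[0,\max_Q\ell]$. Its tangent at $0$ gives
$$\vol(Q\cap\{\ell\geq h\})\leq\vol(Q)(1-h/H)_+^t,\qquad H=\Vol(Q)/\Vol(G).$$
Integrating, we get $(t+1)\ell(g)\leq H\leq\Vol(Q)$. If equality holds throughout, then $\Vol(G)=1$ and $\ell(q)=H$ for some vertex $q$. So the simplex $\conv(G,q)$ has the same volume as $Q$. The last assertion holds because $\ell(x)\geq1$ for every facet.
\end{proof}

The next lemma is Averkov's argument \cite{Ave}, carried out at an arbitrary height.

\begin{lem}\label{PS}
Let $Q$ be a lattice simplex with vertices $q_1,\dots,q_n$, where $n\geq2$. Suppose that $x=\sum\alpha_iq_i$ is the only interior lattice point of $\cone(Q)$ at height $c$. Then all $\alpha_i\leq1$, and $\alpha_1\cdots\alpha_t\leq\alpha_{t+1}+\cdots+\alpha_n$ for $0\leq t<n$.
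\end{lem}

\begin{proof}
If $\alpha_i>1$, then $x-q_i+q_j$ with $j\neq i$ is a second such point. The inequalities
$$|m_0\alpha_i-m_i|<\alpha_i\quad(1\leq i\leq t),\qquad|cm_0-m_1-\cdots-m_t|<1$$
define a symmetric convex set of volume $2^{t+1}\alpha_1\cdots\alpha_t/\sum_{i>t}\alpha_i$. If the assertion fails, Minkowski's theorem gives a nonzero integer solution. Since $\alpha_i\leq1$, it has $m_0\neq0$, and we may take $m_0>0$. Then $(m_0+1)x-\sum_{i=1}^tm_iq_i$ is a second interior lattice point at height $c$.
\end{proof}

\subsection{Projections of convex bodies}
We write $\E_Q$ for the mean over a convex body $Q$. Berwald's inequality \cite{Ber} says that if $\dim Q=t$ and $\varphi\geq0$ is concave on $Q$, then $\bigl(\binom{t+p}{p}\E_Q\varphi^p\bigr)^{1/p}$ is nonincreasing in $p\geq1$.

Let $K\subset\R^d$ be a convex body and $L$ a rational subspace of dimension $r$. Put $Q=K/L$ and $t=d-r$. Let $K_z$ be the fiber of $K$ over $z\in Q$. For a function $\psi$ on $K$, put $\overline\psi(z)=\sup_{K_z}\psi$. This is concave if $\psi$ is. We define the \emph{mean fiber}
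$$F(K,L)=(t+1)\,\E_{z\in Q}K_z,$$
where the mean is the Minkowski average. Up to translation it is a convex body in $L$.

\begin{lem}\label{fiber}
With this notation the following hold.
\begin{enumerate}
\item $\Vol(F(K,L)/L')\geq\Vol(K/L')/\Vol(K/L)$ for every rational $L'\subsetneq L$.
\item $(t+1)\E_Q\overline\psi\geq\frac{d+1}{r+1}\E_K\psi$ for every concave $\psi\geq0$ on $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $p=\dim L/L'$ and $\varphi(z)=\Vol(K_z/L')^{1/p}$. The inequalities of Berwald and Brunn--Minkowski give
$$\frac{\Vol(K/L')}{\Vol(Q)}=\binom{t+p}{p}\E_Q\varphi^p\leq\bigl((t+1)\E_Q\varphi\bigr)^p\leq\Vol(F(K,L)/L').$$

(2) We may assume $r\geq1$. Put $\varphi(z)=\vol(K_z)^{1/r}$, so that $\E_K\psi\leq\E_Q(\overline\psi\varphi^r)/\E_Q\varphi^r$. Apply H\"older's inequality with exponents $r+1$ and $(r+1)/r$, and then Berwald's inequality to both factors. This gives
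$$\binom{d+1}{r+1}\E_Q(\overline\psi\varphi^r)\leq(t+1)\E_Q\overline\psi\cdot\binom dr\E_Q\varphi^r.\qedhere$$
\end{proof}

Part (2) is a form of the local Loomis--Whitney inequality (cf.\ \cite{FGM}).

By Cauchy's projection formula, the following expression, in Euclidean measures, is a norm on $\R^d$:
$$\|v\|=\frac{|v|\vol_{d-1}(K|v^\perp)}{d\vol(K)}.$$
If $\varphi$ is the length, in units of $v$, of the chords of $K$ parallel to $v$, then $1/\|v\|=d\,\E_{K|v^\perp}\varphi$. For a primitive lattice vector $v$ we have $\|v\|=\Vol(K/\R v)/\Vol(K)$. Steiner symmetrization shows that, for any nonzero lattice vector $v$,
\begin{equation}\label{steiner}
\Vol(K)\geq w\Vol(K/\R v)\quad\text{if $K$ contains a translate of $[0,wv]$}.
\end{equation}
For a compact convex set $S\neq\{0\}$ containing $0$, we define a concave function on $K$ by
$$\psi_S(y)=\max\{\theta\geq0: y+\theta S\subset K\}.$$

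\begin{lem}\label{norm}
Let $K,L,Q,r,t$ be as above.
\begin{enumerate}
\item For $v\neq0$ we have $(t+1)\E_Q\overline\psi_{[0,v]}\geq\frac{d+1}{2d(r+1)\|v\|}$. If moreover $v\in L$, then $F(K,L)$ contains a translate of $\bigl[0,\frac{v}{2(r+1)\|v\|}\bigr]$.
\item If $v\notin L$ is a primitive lattice vector, then $\Vol(K/(L+\R v))\leq(r+1)\|v\|\Vol(K/L)$.
\item There are linearly independent primitive lattice vectors $v_1,\dots,v_r\in L$ with $\prod\|v_i\|\leq2^rr!\Vol(K/L)/\Vol(K)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi$ be the chord length function of $v$.

(1) We have $\E_K\psi_{[0,v]}=\E\varphi^2/(2\E\varphi)\geq1/(2d\|v\|)$. Now apply Lemma~\ref{fiber}(2). If $v\in L$, then $K_z$ contains a translate of $\overline\psi_{[0,v]}(z)[0,v]$, and we average over $z$.

(2) Apply Lemma~\ref{fiber}(2) to $\varphi$ and the projection $K/\R v\to K/(L+\R v)$. It gives $t\,\E\overline\varphi\geq1/((r+1)\|v\|)$. The fibers of $K/L\to K/(L+\R v)$ have lattice length at least $\overline\varphi$. Hence $t\,\E\overline\varphi\leq\Vol(K/L)/\Vol(K/(L+\R v))$.

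(3) We use the covariogram $G(v)=\vol(K\cap(K+v))$, as in \cite{GZ}. It is log-concave, and its one-sided derivative at $0$ along $v$ is $-d\|v\|\vol(K)$. Thus $G(v)\leq\vol(K)\eu^{-d\|v\|}$. Let $B$ be the unit ball of the norm in $L$. Then
$$\frac{\vol(K)^2}{\vol(Q)}\leq\int_Q\vol(K_z)^2dz=\int_LG\leq\vol(K)\frac{r!\vol(B)}{d^r}.$$
So $\Vol(K)/\Vol(Q)\leq r!\vol(B)$, and Minkowski's second theorem gives the vectors.
\end{proof}

\subsection{Log canonical centers}
We work on smooth complex varieties and follow \cite{Laz} for multiplier ideals. We write $A(\nu)$ for the log discrepancy of a divisorial valuation $\nu$. An effective $\Q$-divisor $\Delta$ is \emph{lc} if $\nu(\Delta)\leq A(\nu)$ for all $\nu$. In this case the center of a valuation with $\nu(\Delta)=A(\nu)$ is an \emph{lc center}, and $\cJ((1-\epsilon)\Delta)$ is trivial for $0<\epsilon\leq1$. We use three known results.
\begin{itemize}
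\item[(I)] Every irreducible component of the intersection of two lc centers of an lc divisor is an lc center \cite[Proposition~1.5]{Kaw}.
\item[(S)] $\cJ(\Delta;(\mathfrak a+\mathfrak b)^\lambda)=\sum_{\lambda_1+\lambda_2=\lambda}\cJ(\Delta;\mathfrak a^{\lambda_1}\mathfrak b^{\lambda_2})$ for nonzero ideals $\mathfrak a,\mathfrak b$ \cite{Tak,JM}.
\item[(N)] Let $X$ be projective, let $M$ and $D$ be integral divisors, and let $\fm$ be a nonzero ideal with $\mathcal O(D)\otimes\fm$ globally generated. If $M-\Delta-\lambda D$ is nef and big, then $H^1(X,\mathcal O(K_X+M)\otimes\cJ(\Delta;\fm^\lambda))=0$ \cite[Section~9.4]{Laz}.
\end{itemize}
Let $T=(\mathbb C^*)^d$, with coordinates $z_1,\dots,z_d$ and identity $\one$.

\begin{lem}\label{replace}
Let $\Delta$ be lc near $\one\in T$, with an lc center $H\ni\one$. Let $f,g$ be regular functions with $f|_H=g|_H\neq0$, and let $\lambda\geq0$ be rational. If $\Delta+\lambda\dv f$ is lc near $\one$, then so is $\Delta+\lambda\dv g$.
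\end{lem}

\begin{proof}
Let $I$ be the ideal of $H$, so that $f\in(g)+I$. For small rational $\epsilon>0$, the ideal $\cJ\bigl((1-\epsilon)\Delta;((g)+I)^{(1-\epsilon)\lambda}\bigr)$ is trivial at $\one$. By (S), so is $\cJ((1-\epsilon)\Delta;g^{\lambda_1}I^{\lambda_2})$ for some $\lambda_1+\lambda_2=(1-\epsilon)\lambda$. Fix $\nu$ with center $H$ and $\nu(\Delta)=A(\nu)$. Then $\lambda_2\nu(I)<\epsilon A(\nu)$. Thus $\lambda_1\to\lambda$ as $\epsilon\to0$, and the lemma follows.
\end{proof}

\begin{lem}\label{nadel}
Let $\Delta=\sum\lambda_i\dv f_i$ be lc on $T$, where the $\lambda_i\geq0$ are rational, and suppose that $\{\one\}$ is an lc center. Put $B=\sum\lambda_iN(f_i)$, where $N(f_i)$ is the Newton polytope. Then $B+\Z^d=\R^d$.
\end{lem}

\begin{proof}
Let $\square=[0,1]^d$. Since $B$ is compact, it is enough to find a lattice point in $B'=B+2\eta\square+y$ for all $y\in\Q^d$ and all rational $\eta>0$.

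Choose a smooth projective toric variety $X$ whose fan refines the normal fans of $\square$ and of the $N(f_i)$. Let $D_B$, $D_{B'}$ and $D_\square$ be the nef invariant $\Q$-divisors of these polytopes. The closure $\overline\Delta$ is $\Q$-linearly equivalent to $D_B$. Let $\fm$ be the base ideal of the sections $z_i-1$ of $D_\square$. Put $M=\lceil D_{B'}\rceil$ and $\Gamma=M-D_{B'}+(1-\epsilon)\overline\Delta$. Then
$$M-\Gamma-\eta D_\square\sim_\Q\epsilon D_B+\eta D_\square$$
is nef and big. The ideal $\cJ(\Gamma;\fm^\eta)$ is trivial on $T\setminus\{\one\}$. For small $\epsilon>0$ it is nontrivial at $\one$, because $\{\one\}$ is an lc center. So $\one$ is an isolated point of its zero scheme, and (N) gives $H^0(X,K_X+M)\neq0$. This space has a basis indexed by the interior lattice points of $B'$.
\end{proof}

\section{Bounding covering radii}

\subsection{Monomial systems}
A \emph{system} consists of a nonempty finite set $\mathcal A\subset\Z^d$ and a positive integer $m$. Let $U$ be the span of the monomials $z^\alpha$ with $\alpha\in\mathcal A$. A basis $f_1,\dots,f_n$ of $U$ defines the \emph{basis divisor} $D=\frac1{mn}\sum\dv f_i$ on $T$.

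A basis is \emph{adapted} to a filtration if each member of the filtration is spanned by basis elements. Any two filtrations have a common adapted basis. A valuation $\nu$ filters $U$, and the adapted bases are those that maximize $\nu(D)$.

A \emph{configuration} is a finite list of systems with rational coefficients $\lambda_a\geq0$, such that $\sum\lambda_aD_a$ is lc on $T$ for \emph{every} choice of basis divisors $D_a$. A divisorial valuation $\nu$ is \emph{tight} if $\sum\lambda_a\nu(D_a)=A(\nu)$ for some choice, and hence for every choice adapted to $\nu$. The \emph{centers} of the configuration are $T$ and the centers of its tight valuations.

\begin{lem}\label{subtorus}
Every configuration has a smallest center $H$ through $\one$, and $H$ is a subtorus.
\end{lem}

\begin{proof}
Given two tight valuations, choose bases adapted to both. By (I), the components of the intersection of two centers are centers. So a center $H\ni\one$ of least dimension lies in every center through $\one$. Translations of $T$ preserve each $U$, so they permute the centers. Hence $h^{-1}H=H$ for all $h\in H$, and $H$ is a closed irreducible subgroup.
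\end{proof}

The \emph{kernel} of the configuration is the rational subspace $L$ spanned by the characters that are trivial on $H$.

\begin{lem}\label{add}
Suppose that a configuration has kernel $L$. Take a further system with $|\mathcal A|\geq2$ such that $\mathcal A\to\R^d/L$ is injective. There is a largest coefficient with which it can be appended to the configuration, and this coefficient is rational. The new kernel contains $L$ for any allowed coefficient, and strictly contains $L$ for the largest one.
\end{lem}

\begin{proof}
Some element of the new space vanishes at $\one$, so the allowed coefficients are bounded. The choices of bases are parametrized by a variety. Stratify it so that there is a simultaneous log resolution over each stratum. The conditions on the new coefficient then reduce to finitely many rational linear inequalities. So the largest coefficient exists and is rational. For that coefficient, some tight valuation is positive on a new basis divisor $D$. After a translation, its center passes through $\one$.

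Old tight valuations stay tight, so $H$ remains a center. The new monomials restrict to distinct characters of $H$. Hence $D$ does not contain $H$, and the smallest center becomes strictly smaller.
\end{proof}

\subsection{Cutting down the center}\label{process}
Fix a convex body $K$ with $0$ in its interior and nonzero vectors $v_1,\dots,v_r$, where $r\geq0$. Put $S_0=K$ and $S_i=[0,v_i]$. Fix also a rational $\delta>0$, a number $0<\eta<1$, and a finite set $\cB\subset\R^d_{>0}$.

We build a configuration in steps, starting from the empty one. Each step has a label $i\in\{0,\dots,r\}$ and a duration $t\geq0$. Let $L$ be the current kernel, and put $Q=K/L$ and $j=\dim Q$. For a step with label $i$, choose $m$ and $\mathcal A\subset mK\cap\Z^d$, injecting into $\R^d/L$, such that
\begin{equation}\label{A1}
\frac1{|\mathcal A|}\sum_{\alpha\in\mathcal A}\psi_{S_i}(\alpha/m)\geq(1-\eta)\E_Q\overline\psi_{S_i}.
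\end{equation}
If $j\geq1$, we also require $|\mathcal A|\geq2$ and, for all $b\in\cB$,
\begin{equation}\label{A2}
\bigl(j!\,|\mathcal A|\,b_1\cdots b_j\bigr)^{1/j}-2\sum_{l\leq j}b_l\geq(1-\eta)\,m\bigl(b_1\cdots b_j\Vol(Q)\bigr)^{1/j}.
\end{equation}
This is possible for large $m$. Indeed, take a convex body $Q'\subset\operatorname{int}Q$ of almost full volume. Over each point of $Q'$, the function $\psi_{S_i}$ almost attains its maximum in a fixed compact subset of $\operatorname{int}K$. For large $m$, every lattice point of $mQ'$ therefore has a lift $\alpha\in mK\cap\Z^d$ at which $\psi_{S_i}(\alpha/m)$ is almost maximal on the fiber. Let $\mathcal A$ consist of one such lift for each point.

We append this system with coefficient $(j+1)t$. The labels $1,\dots,r$ are used first, in turn, each for total duration $\delta$. Such a step lasts until either its label has used up its time or the largest coefficient of Lemma~\ref{add} is reached. If $j=0$, the system is one monomial and the second condition never applies. Afterwards we use the label $0$, always with the largest coefficient, for as long as $L\neq\R^d$.

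By Lemma~\ref{add}, the process ends after at most $d+r$ steps, and then $\{\one\}$ is a center. Let $L_a,j_a,t_a,U_a$ be the data of step $a$, and put
$$J=\sum_aj_at_a.$$

\begin{lem}\label{cost}
For every $b\in\cB$,
$$(1-\eta)\sum_{a:\,j_a\geq1}j_at_a\bigl(b_1\cdots b_{j_a}\Vol(K/L_a)\bigr)^{1/j_a}\leq b_1+\cdots+b_d.$$
\end{lem}

\begin{proof}
Let $H_a$ be the smallest center just before step $a$. These subtori decrease. So we can choose coordinates on $T$ with $H_a=\{z_l=1\text{ for }l>j_a\}$ for all $a$. Let $U_a'$ be the image of $U_a$ under setting $z_l=1$ for $l>j_a$. The map $U_a\to U_a'$ is bijective and does not change restrictions to $H_a$.

We replace $U_a$ by $U_a'$ one step at a time, starting with the last. We claim that all choices of bases continue to give divisors that are lc near $\one$. Suppose that this first fails when $U_a$ is replaced, as witnessed by a valuation $\nu$. Then $H_a\neq T$. Let $\nu_a$ be a valuation with center $H_a$ which is tight for the steps before $a$. Change the bases of those steps to bases adapted to both $\nu$ and $\nu_a$. Then $\nu$ still witnesses the failure. The sum $\Delta$ of all terms other than the $a$-th is lc near $\one$, and it has $H_a$ as an lc center. Adding the $a$-th term for the corresponding basis of $U_a$ keeps it lc near $\one$. This contradicts Lemma~\ref{replace}, applied to the products of the two bases. The claim follows.

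Let $\nu_b$ be the monomial valuation with $\nu_b(z_l-1)=b_l$. By the claim, for any basis divisors $D'_a$ of the $U_a'$,
\begin{equation}\label{test}
\sum_a(j_a+1)t_a\,\nu_b(D_a')\leq b_1+\cdots+b_d.
\end{equation}
For irrational $b$ this follows by continuity. Consider a step with $j=j_a\geq1$ and $n=\dim U_a'$. The elements of $U'_a$ involve only $z_1,\dots,z_j$. At most $(x+\sum_{l\leq j}b_l)^j/(j!\,b_1\cdots b_j)$ monomials in $z_1-1,\dots,z_j-1$ have value at most $x$. So the $p$-th smallest value in an adapted basis is at least $(j!\,p\,b_1\cdots b_j)^{1/j}-\sum_{l\leq j}b_l$. Since $\frac1n\sum_{p\leq n}p^{1/j}\geq\frac j{j+1}n^{1/j}$, condition \eqref{A2} gives
$$(j+1)\nu_b(D_a')\geq(1-\eta)\,j\bigl(b_1\cdots b_j\Vol(K/L_a)\bigr)^{1/j}.$$
Insert this into \eqref{test}.
\end{proof}

\begin{lem}\label{inclusion}
For $0\leq i\leq r$, put
$$\theta_i=(1-\eta)\sum_{a\text{ with label }i}t_a(j_a+1)\E_{K/L_a}\overline\psi_{S_i}.$$
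There is a polytope $B$ with $B+\Z^d=\R^d$ and
$$B+\sum_{i=1}^r\theta_iS_i\subset\bigl((1+\eta)J+r\delta\bigr)K.$$
\end{lem}

\begin{proof}
For a step with label $i$, filter $U_a$ by the values $\psi_{S_i}(\alpha/m)$ of its monomials. If $f$ has value $\theta$ in this filtration, then $\frac1mN(f)+\theta S_i\subset K$. Choose bases adapted to these filtrations and to a tight valuation with center $\{\one\}$. Let $B$ be the polytope that Lemma~\ref{nadel} attaches to the resulting divisor. An adapted basis has the same multiset of values as the monomial basis. Adding the inclusions and using \eqref{A1}, we obtain
$$B+\theta_0K+\sum_{i=1}^r\theta_iS_i\subset\Bigl(\sum_a(j_a+1)t_a\Bigr)K.$$
Let $t^0$ be the total duration of the steps with label $0$. These steps have $j_a\geq1$, so $t^0\leq J$. The function $1-\overline\psi_K$ is the gauge of $K/L_a$, whose mean is $j_a/(j_a+1)$. Hence $\theta_0=(1-\eta)t^0$. The right-hand side is $(J+r\delta+t^0)K$, and we cancel the summand $\theta_0K$.
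\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Translate $K$ so that $0$ is interior, and take $r=0$ and $\cB=\{b\}$. Lemma~\ref{cost} gives $(1-\eta)J\leq\sum b_i$, and Lemma~\ref{inclusion} gives $\mu(K)\leq(1+\eta)J$. Let $\eta\to0$.
\end{proof}

\subsection{A refinement for polytopes of given degree}

\begin{prop}\label{box}
Let $P$ be a $d$-dimensional lattice polytope of degree $s\geq2$, let $b$ be admissible for $P$, and let $0<\gamma\leq1/(10s^2)$. Let $w_1,\dots,w_r$, with $r\leq s$, be vectors with
$$\|w_i\|\leq\frac{\gamma}{2s(s+1)}$$
in the norm defined by $P$. If $\lambda>\sum b_i+\gamma$, then the interior of every translate of $\lambda P$ contains a lattice translate of $\sum_i[0,w_i]$.
\end{prop}

\begin{proof}
We may assume $w_i\neq0$. Run the process of Subsection~\ref{process} for a translate $K$ of $P$, with $v_i=w_i/\|w_i\|$. Let $\cB$ consist of $b$ and the vectors $(1,\dots,1,\gamma,\dots,\gamma)$. Take $\eta$ small, and take a rational $\delta\leq\gamma/s$ with $(1-\eta)\delta(d+1)/d\geq\gamma/s$.

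Let $\rho$ be the largest value of $\dim L_a$ among the steps with nonzero label. We claim that $\rho\leq s$. Apply Lemma~\ref{cost} to the vector in $\cB$ that ends in exactly $\rho$ entries $\gamma$. Every projection of $P$ has normalized volume at least $1$. So the quantity under the root is at least $1$ for steps with label $0$. It is at least $\gamma^\rho$ for the other steps, whose total duration is at most $\gamma$. Since $jx^{1/j}\geq j+\log x$, we find, as $\eta\to0$,
$$J\leq d-\rho+\rho\gamma\bigl(1+\log(1/\gamma)\bigr)+o(1)\leq d-\rho+2\rho\sqrt\gamma+o(1).$$
The polytope $(d-s)P$ has no interior lattice point. Thus $d-s\leq\mu(P)\leq(1+\eta)J+\gamma$ by Lemma~\ref{inclusion}. Hence $\rho(1-2\sqrt\gamma)\leq s+\gamma+o(1)$. As $(s+1)(1-2\sqrt\gamma)>s+\gamma$, the claim holds for small $\eta$.

Lemma~\ref{norm}(1) now gives $\theta_i\geq\gamma/(2s(s+1))$ for $i\geq1$. Also $(1-\eta)J\leq\sum b_i$. For small $\eta$, Lemma~\ref{inclusion} yields $B+\sum[0,w_i]\subset\operatorname{int}(\lambda K)$. Every translate of $B$ contains a lattice point, which proves the proposition.
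\end{proof}

\section{Product-sum inequalities for slopes}

Throughout this section, $P$ is a $d$-dimensional lattice polytope of degree $s\geq8$ with $h_s^*=k$. We put $c=d+1-s$ and assume
\begin{equation}\label{large}
\Vol(P)\geq(k+1)u_s^2.
\end{equation}

\subsection{Comparison with the Sylvester sequence}
Define
$$(\sigma_1,\dots,\sigma_d)=\Bigl(\underbrace{1,\dots,1}_{c-1},\frac1{1+u_1},\dots,\frac1{1+u_{s-1}},\frac1{u_s}\Bigr).$$
By \eqref{syl}, this sequence has sum $c$ and product $u_s^{-2}$, and
\begin{equation}\label{sigma}
\sum_{h>i}\sigma_h=\sigma_1\cdots\sigma_i=\frac1{u_{i-c+2}}\qquad(c-1\leq i<d).
\end{equation}

Let $1\geq\beta_1\geq\cdots\geq\beta_d>0$ be any sequence. An index $0\leq i<d$ is a \emph{corner} if $i=0$ or $\beta_i>\beta_{i+1}$. Put
$$W_i=\frac1{\beta_1\cdots\beta_i},\qquad\tau_i=\sum_{h>i}\beta_h,\qquad Y_i=\sum_{h\leq i}\log\frac{\sigma_h}{\beta_h}.$$
Note that $Y_i\geq0$ for $i<c$. From $\log x\leq2(\sqrt x-1)$ we get $\sigma-\beta\geq\beta\log(\sigma/\beta)+(\sqrt\sigma-\sqrt\beta)^2$. Abel summation then gives, for $0\leq i<l\leq d$,
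\begin{equation}\label{abel}
\begin{split}
\sum_{i<h\leq l}(\sigma_h-\beta_h)\geq{}&\beta_lY_l-\beta_{i+1}Y_i+\sum_{i<h<l}(\beta_h-\beta_{h+1})Y_h\\
&+\sum_{i<h\leq l}(\sqrt{\sigma_h}-\sqrt{\beta_h})^2.
\end{split}
\end{equation}
Only corners contribute to the first sum on the right. The following majorization argument is of the kind used by Soundararajan \cite{Sou} for unit fractions.

\begin{lem}\label{compare}
Suppose that $W_d\geq u_s^2$ and that $\tau_i\geq1/W_i$ for every corner $i\geq c-1$. Then $Y_i\geq0$ at every corner, and
$$c-\tau_0\geq\sum_{0<h<d}(\beta_h-\beta_{h+1})Y_h+\sum_{h=1}^d(\sqrt{\sigma_h}-\sqrt{\beta_h})^2.$$
In particular, if also $\tau_0\geq c$, then $\beta=\sigma$.
\end{lem}

\begin{proof}
We have $Y_d\geq0$. Suppose that $i$ is the last corner with $Y_i<0$. Then $i\geq c$. Now \eqref{abel} with $l=d$ and \eqref{sigma} give $\tau_i<\sigma_1\cdots\sigma_i<1/W_i$, a contradiction. The displayed inequality follows from \eqref{abel} with $i=0$ and $l=d$.
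\end{proof}

\subsection{The slopes of a lattice polytope}
For $0\leq j<d$, let $V_j$ be the least normalized volume of a projection of $P$ of rank $j$. This is a positive integer, and $V_0=1$. Put $V_d=\Vol(P)/(k+1)$. Let $j\mapsto\log W_j$ be the greatest convex minorant of $j\mapsto\log V_j$. From now on $\beta_j=W_{j-1}/W_j$, and we call these numbers the \emph{slopes} of $P$.

We have $1\geq\beta_1\geq\cdots\geq\beta_d>0$ and $W_d=V_d\geq u_s^2$. The vector $\beta$ is admissible for $P$. At each corner $i$ we have $W_i=V_i$. There we fix a subspace $L^i$ of codimension $i$ with $\Vol(P/L^i)=W_i$, and put $F_i=F(P,L^i)$. These subspaces need not be nested.

\begin{lem}\label{few}
Let $i$ be a corner. Then $(\beta_{i+1},\dots,\beta_d)$ is admissible for $F_i$, and $\Vol(F_i)\geq(k+1)W_d/W_i$. Some translate of $F_i/W_i$ in $L^i$ has at most $k$ lattice points in its relative interior.
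\end{lem}

\begin{proof}
The first two assertions follow from Lemma~\ref{fiber}(1). Let $Q=P/L^i$ have centroid $g$, and let $x$ be the image of an interior lattice point of $cP$. By Lemma~\ref{centroid}, $x-(i+1)g/W_i\in\cone(Q)$. This is also true for $i=0$. By convexity, the fiber of $P$ over $g$ contains the average $F_i/(i+1)$ of the fibers. Hence the fiber of $cP$ over $x$ contains a translate of $F_i/W_i$. The relative interior of this fiber lies in the interior of $cP$.
\end{proof}

Put $C=2s(s+1)^2$. We shall use the inequalities
\begin{equation}\label{numbers}
\eu(3C)^3<u_s^{1/2},\qquad\eu(Cs)^s<u_s^{11/8},\qquad(10\eu Cs^2)^s<u_s^2.
\end{equation}
For $s=8$ we have $C=1296$ and $u_8>u_6^4=3263442^4>10^{26}$. The inequalities then follow from $\eu(3C)^3<10^{12}$, $\eu(Cs)^s<10^{33}$ and $10\eu Cs^2<2.3\cdot10^6$. When $s\geq8$ increases by one, $\log u_s$ more than doubles, while the logarithms of the left-hand sides do not. So \eqref{numbers} holds for all $s\geq8$.

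Set $\epsilon=\beta_d$ and $\gamma=C\epsilon$.

\begin{lem}\label{small}
We have $\gamma\leq1/(10s^2)$, and at most $s$ slopes are smaller than $\gamma$.
\end{lem}

\begin{proof}
By Theorem~\ref{cover}, $\tau_0\geq\mu(P)\geq d-s$. That is, $\sum(1-\beta_h)\leq s$. For $\epsilon\leq x\leq1$ we have $\log(1/x)\leq(1-x)(1+\log(1/\epsilon))$. Hence $u_s^2\leq W_d\leq(\eu/\epsilon)^s$, and \eqref{numbers} gives the bound on $\gamma$. The second assertion follows because $(s+1)(1-\gamma)>s$.
\end{proof}

\begin{lem}\label{contained}
Let $i\geq c-1$ be a corner with $i=0$ or $\beta_i\geq\gamma$. Then $L^i$ contains every primitive lattice vector $v$ with $(s+1)\|v\|<\gamma$.
\end{lem}

\begin{proof}
We have $\dim L^i\leq s$. If $v\notin L^i$, then $i\geq1$, and Lemma~\ref{norm}(2) gives $W_{i-1}\leq V_{i-1}\leq(s+1)\|v\|W_i$. This means $\beta_i<\gamma$.
\end{proof}

We first prove the product-sum inequalities with an error term.

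\begin{prop}\label{approx}
We have $\tau_0+\gamma\geq c$. Moreover $\tau_i+\gamma\geq1/W_i$ for every corner $i$ as in Lemma~\ref{contained}.
\end{prop}

\begin{proof}
Let $d-r$ be the last corner. The last $r$ slopes equal $\epsilon$, so $r\leq s$. By Lemma~\ref{norm}(3), applied to $L^{d-r}$, there are independent primitive lattice vectors $v_1,\dots,v_r$ with
$$\prod\|v_l\|\leq\frac{2^rr!\,\epsilon^r}{k+1}\leq\frac{\theta^r}{k+1},\qquad\text{where }\theta=(s+1)\epsilon=\frac\gamma{2s(s+1)}.$$
Let $n_l=\lfloor\theta/\|v_l\|\rfloor$ and $Z=\sum[0,n_lv_l]$. Then $Z$ contains at least $\prod(n_l+1)\geq k+1$ lattice points. Since $cP$ has only $k$ interior lattice points, Proposition~\ref{box} gives $c\leq\tau_0+\gamma$.

Let $i$ be a corner as in the statement. By Lemma~\ref{contained}, $v_l\in L^i$ whenever $n_l\geq1$. By Lemma~\ref{norm}(1), the body $(\gamma/s)F_i$ contains a translate of $[0,n_lv_l]$. So $\gamma F_i$ contains a translate of $Z$. By Theorem~\ref{cover} and Lemma~\ref{few}, every translate of $\tau_iF_i$ in $L^i$ contains a lattice point. Thus every translate of $(\tau_i+\gamma)F_i$ contains $k+1$ lattice points. Now Lemma~\ref{few} gives $\tau_i+\gamma\geq1/W_i$.
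\end{proof}

\begin{prop}\label{gap}
We have $\beta_{d-1}\geq\gamma$.
\end{prop}

\begin{proof}
Suppose that exactly $n\geq2$ slopes are smaller than $\gamma$. By Lemma~\ref{small}, $n\leq s$. So $t=d-n$ is a corner with $t\geq c-1$, and $\tau_t\leq n\gamma$. Put $u=u_{s-n+1}=1/(\sigma_1\cdots\sigma_t)$ and $y=1/(u\gamma)$. We claim that
\begin{equation}\label{Yt}
Y_t\leq n+1-y.
\end{equation}

If $Y_t\leq0$, then $1/u\leq1/W_t\leq(n+1)\gamma$ by Proposition~\ref{approx}. So $y\leq n+1$, and \eqref{Yt} holds.

Assume now that $Y_t>0$ and that \eqref{Yt} fails. Then $t\geq1$, and $\beta_t\geq\gamma$ gives $\tau_t+\gamma<1/u+\beta_tY_t$. Let $i<t$ be such that $Y_h\geq0$ at all corners $h$ with $i<h<t$. By \eqref{abel} with $l=t$, and \eqref{sigma},
$$\tau_i+\gamma<\sum_{h>i}\sigma_h+\beta_{i+1}Y_i.$$
If some corner $i<t$ has $Y_i<0$, take the last one. Then $i\geq c$ and $\tau_i+\gamma<\sigma_1\cdots\sigma_i<1/W_i$. If there is no such corner, take $i=0$ and get $\tau_0+\gamma<c$. Both conclusions contradict Proposition~\ref{approx}. This proves \eqref{Yt}.

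Since $1/\epsilon=Cuy$ and $y^n\eu^{-y}\leq n^n\eu^{-n}$, we obtain
$$u_s^2\leq W_d\leq W_t\epsilon^{-n}\leq u\,\eu^{n+1-y}(Cuy)^n\leq\eu(Cn)^nu^{n+1}.$$
We have $u^{n+1}\leq u_s^{(n+1)/2^{n-1}}$. The exponent is at most $3/2$ for $n=2,3$, and at most $5/8$ for $n\geq4$. In both cases this contradicts \eqref{numbers}.
\end{proof}

In particular $d-1$ is a corner. Let $v$ be a primitive generator of the line $L^{d-1}$. Then
$$\|v\|=W_{d-1}/\Vol(P)=\epsilon/(k+1).$$
This single direction allows us to remove the error term.

\begin{prop}\label{exact}
For every corner $i\geq c-1$ we have $\beta_1\cdots\beta_i\leq\sum_{h>i}\beta_h$.
\end{prop}

\begin{proof}
By Proposition~\ref{gap} and Lemma~\ref{contained}, $v\in L^i$. By Lemma~\ref{norm}(1), $F_i$ contains a translate of $[0,wv]$, where
$$w=\frac{k+1}{2(s+1)\epsilon}\geq\frac{k+1}{\beta_{d-1}}.$$
Extend $v$ to a basis of $L^i\cap\Z^d$, and replace $v$ by $(k+1)v$. This gives a sublattice $\Lambda$ of index $k+1$. We claim that $(\beta_{i+1},\dots,\beta_d)$ is admissible for $F_i$ with respect to $\Lambda$.

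Let $F_i/L'$ be a projection of rank $j\geq1$. If $v\in L'$, the two lattices have the same image, and Lemma~\ref{few} applies. Otherwise, passing to $\Lambda$ divides the volume by at most $k+1$. So it is enough to show that $\Vol(F_i/L')\geq(k+1)W_{i+j}/W_i$ in the original lattice. For $L'=0$ this is in Lemma~\ref{few}. For $L'\neq0$ we have $i+j\leq d-1$, and \eqref{steiner} gives
$$\Vol(F_i/L')\geq w\Vol(F_i/(L'+\R v))\geq\frac{k+1}{\beta_{i+j}}\cdot\frac{W_{i+j-1}}{W_i}=(k+1)\frac{W_{i+j}}{W_i}.$$

By Theorem~\ref{cover}, every translate of $\tau_iF_i$ in $L^i$ meets each of the $k+1$ cosets of $\Lambda$ in $L^i\cap\Z^d$. Lemma~\ref{few} now gives $\tau_i\geq1/W_i$.
\end{proof}

\begin{thm}\label{slopes}
Under assumption \eqref{large}, we have $\beta=\sigma$. In particular, $\Vol(P)=(k+1)u_s^2$ and $\Vol(P/\R v)=u_s$.
\end{thm}

\begin{proof}
By Proposition~\ref{exact}, Lemma~\ref{compare} applies. So it is enough to prove $\tau_0\geq c$. For $c=1$ this is the case $i=0$ of Proposition~\ref{exact}.

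Let $c\geq2$. By Proposition~\ref{approx} and Lemma~\ref{small}, $c-\tau_0\leq\gamma\leq1/640$. Lemma~\ref{compare} then gives $|\sqrt{\beta_h}-\sqrt{\sigma_h}|<1/25$ for all $h$. Thus $\beta_{c-1}>0.92$ and $\beta_c<0.56$. So $c-1$ is a corner, and $W_{c-1}$ is an integer. The same lemma gives $0.36\log W_{c-1}\leq1/640$, whence $W_{c-1}=1$. Therefore $\beta_1=\cdots=\beta_{c-1}=1$. Proposition~\ref{exact} gives $\tau_{c-1}\geq1$, so $\tau_0\geq c$.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{main}]
The inequality follows from Theorem~\ref{slopes}. By \eqref{syl}, the simplex $S_{s,k}$ has normalized volume $(k+1)u_s^2$, and its interior lattice points are $(1,\dots,1,l)$ for $1\leq l\leq k$. So it attains the bound, and so do its iterated pyramids.

Conversely, suppose that $P$ attains the bound, and write $u=u_s$. By Theorem~\ref{slopes}, $Q=P/\R v$ has dimension $d-1$ and normalized volume $u$. Let $g$ be its centroid. Choose lattice coordinates in which $v$ is the last basis vector. Then $\cone(P)$ lies between the graphs of a convex function $f_-$ and a concave function $f_+$ on $\cone(Q)$. Both are homogeneous of degree one. The function $\varphi=f_+-f_-$ is nonnegative and superadditive, and $d\,\E_Q\varphi=(k+1)u$.

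Let $x$ be an interior lattice point of $cQ$. Such a point exists, since $cP$ has one. Put $x'=x-(d/u)g$. By Lemma~\ref{centroid}, $x'\in\cone(Q)$, and so
\begin{equation}\label{chain}
\varphi(x)\geq\varphi(x')+\frac du\varphi(g)\geq\frac du\E_Q\varphi=k+1.
\end{equation}
An open interval of length at least $k+1$ contains at least $k$ integers. It contains exactly $k$ only if its length is $k+1$ and its ends are integers. Hence $x$ is unique, $f_-(x)\in\Z$, and equality holds throughout \eqref{chain}. Equality in Jensen's inequality forces $\varphi$ to be linear. Then $f_-$ and $f_+$ are linear too.

Since $\varphi(x')=0$, the point $x'$ lies on the boundary of $\cone(Q)$. So some facet form $\ell$ satisfies $1\leq\ell(x)=d\,\ell(g)/u\leq1$. By the equality case of Lemma~\ref{centroid}, $Q$ is a simplex with a vertex $q_d$ such that $\ell(q_d)=u$ and $\ell$ vanishes on the other vertices $q_1,\dots,q_{d-1}$. Write $x=\sum\alpha_iq_i$. Then $\alpha_d=1/u$, and every $\alpha_i$ is a positive integer multiple of $1/u$. So we may order the vertices such that $\alpha_1\geq\cdots\geq\alpha_d$.

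By Lemma~\ref{PS}, all $\alpha_i\leq1$ and the sequence $\alpha$ satisfies the product-sum inequalities. The last of these gives $\prod\alpha_i\leq u^{-2}$. Also $\sum\alpha_i=c$. Lemma~\ref{compare} yields $\alpha=\sigma$. Thus $x'=\sum_{i<d}(\sigma_i-1/u)q_i$ with positive coefficients. It follows that $\varphi(q_i)=0$ for $i<d$ and $\varphi(q_d)=(k+1)u$.

We identify the lattice by a coprimality argument, as in \cite{AKN15,Zou}. Put $p_j=(q_{c-1+j}-q_d)/(1+u_j)$ for $1\leq j<s$. By \eqref{syl},
$$p_1+\cdots+p_{s-1}=x-(q_1+\cdots+q_{c-1})-q_d.$$
The right-hand side is a lattice vector, and the numbers $1+u_j$ are pairwise coprime. So each $p_j$ is a lattice vector. The function $f_-$ is integral at $x$ and at the vertices of $Q$, so the same argument gives $f_-(p_j)\in\Z$.

The vectors $q_1,\dots,q_{c-1},q_d,p_1,\dots,p_{s-1}$ have determinant $\pm u/\prod_{j<s}(1+u_j)=\pm1$. They are therefore a lattice basis, and $f_-$ is an integral linear form. After a unimodular shear we have $f_-=0$. The vertices of $P$ are then
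$$q_1,\dots,q_{c-1},\qquad q_d,\qquad q_d+(1+u_j)p_j\ \ (1\leq j<s),\qquad q_d+(k+1)u\,v.$$
This is the $(c-1)$-fold lattice pyramid over $S_{s,k}$, and $c-1=d-s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) is the case $d=s$ of Theorem~\ref{main}. A Gorenstein polytope has a palindromic $h^*$-polynomial, so it has $k=1$. The simplex $S_{s,1}$ is a translate of a reflexive simplex, because $(1,\dots,1)$ has lattice distance one from each facet. So $S_{s,1}$ and its iterated pyramids are Gorenstein. This proves (2).

For (3), let $P$ be the polytope of $A$. Then $A^d=\Vol(P)$, and $h^0(X,K_X+mA)$ counts the interior lattice points of $mP$. So $P$ has degree $s$, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
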